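\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exa}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\cN}{\mathcal N}
\newcommand{\St}{\mathsf S}
\newcommand{\Op}{O_\prec}
\newcommand{\eb}{\eta^\flat}

\title{Curvature flow from non-monotone Glauber-Kawasaki dynamics\\ at all polynomial scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Glauber-Kawasaki dynamics with finitely many particle types on the discrete torus of side $N$ in dimension $d\ge3$. Particles are stirred at rate $N^2$. They change type at rate $K$ by an arbitrary local rule whose reaction-diffusion system has a stable standing wave. We show that throughout the range $N^\epsilon\le K\le N^{2-\epsilon}$ flat interfaces determine the motion of curved ones: the normal velocity is the mean curvature plus the velocity of a flat interface with the same normal. If the rule is symmetric in the two phases, flat interfaces stay in place for all polynomial times, and the limit is mean curvature flow.

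Neither the particle system nor the reaction-diffusion system needs a comparison principle. The main tool is a stability estimate for the hierarchy of correlation functions, proved by induction on the time scale.
\end{abstract}

\section{Introduction}

Glauber-Kawasaki dynamics is a Markov process of particles on $\T_N^d=(\Z/N\Z)^d$ with generator
\begin{equation}\label{LN}
L_N=N^2L_K+KL_G .
\end{equation}
The Kawasaki part $L_K$ exchanges the contents of neighboring sites. The Glauber part $L_G$ changes the content of one site at a rate that depends on its surroundings. For constant $K$ the densities converge as $N\to\infty$ to a solution of
\begin{equation}\label{RD}
\partial_t\rho=\Delta\rho+Kf(\rho);
\end{equation}
see \cite{DFL,DN}. Suppose that two stable zeros of $f$ are joined by a standing wave. For large $K$, equation \eqref{RD} then has transition layers of width $K^{-1/2}$. These move by the mean curvature flow $V=\kappa$, where $V$ is the normal velocity and $\kappa$ is the sum of the principal curvatures.

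We ask how fast $K=K(N)$ may grow if the particle system is to follow this flow. A layer is $N/\sqrt K$ sites wide, and stirring can establish local equilibrium inside it only if this number diverges. The natural range is therefore $1\ll K\ll N^2$.

Earlier work covers the lower end of this range. Using correlation functions, Bonaventura \cite{Bon} and Katsoulakis and Souganidis \cite{KS} allow $K$ to be a small power of $N$, and \cite{KS} goes past singularities. The relative entropy method handles more general exchange rates, but needs $K=O(\log N)$ or less \cite{FT,EFHPS,FMST,Fu}. Arguments based on voting duals \cite{EFP,HD,HL} use monotone rules and a strong separation of scales. Our starting point is \cite{FMST}, where Funaki, van Meurs, Sethuraman and Tsunoda pose the problem of reaching powers of $N$. The interest of $K=N^\gamma$ with large $\gamma<2$ is pointed out in \cite{FLS}.

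These works all compare the particle system with its mean-field approximation. Such a comparison cannot cover the whole range. Put $n=N/\sqrt K$. Heuristically, correlations between nearby sites change $f$ by an amount of order $n^{-2}$, and this moves the interface at speed $\sqrt K\,n^{-2}=K^{3/2}/N^2$. When $\gamma$ is close to $2$, even a change of order $n^{-100}$ is visible.

We instead compare a curved interface with a flat interface \emph{of the same particle system}. We prove that, for every exponent $\gamma<2$, the corrections of all orders act only through the speed of flat interfaces. A symmetry between the phases makes this speed vanish.

\subsection{The Glauber-Kawasaki dynamics}

Each site carries a type from a finite set $S$ with $I+1$ elements. We identify $S$ with the set consisting of the origin and the unit vectors of $\R^I$. Densities then take values in the simplex spanned by $S$. For a profile $\rho$ with values in this simplex, $\nu_\rho$ denotes the product measure with mean $\rho$. The generators are
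\[
L_Kg(\eta)=\frac12\sum_{|x-y|=1}\{g(\eta^{x,y})-g(\eta)\},\qquad
L_Gg(\eta)=\sum_x\sum_{i\in S}c_i(\tau_x\eta)\{g(\eta^{x,i})-g(\eta)\}.
\]
Here $\eta^{x,y}$ has the types at $x$ and $y$ exchanged, $\eta^{x,i}$ has type $i$ at $x$, and $\tau_x$ is the shift. The rates $c_i\ge0$ are arbitrary local functions. The reaction term is
\[
f(\rho)=E^{\nu_\rho}[R],\qquad R(\eta)=\sum_{i\in S}c_i(\eta)(i-\eta_0).
\]
We always assume the following.
\begin{itemize}
\item[(W)] The equation $U''+f(U)=0$ has a solution on $\R$ with values in a compact subset of the open simplex. It converges exponentially to $\alpha_1$ at $-\infty$ and to $\alpha_2\ne\alpha_1$ at $+\infty$. The spectrum of $\partial_z^2+f'(U)$ on $L^2(\R;\R^I)$ consists of an algebraically simple eigenvalue $0$ and a part in $\{\operatorname{Re}\lambda\le-c\}$, for some $c>0$.
\end{itemize}
This is the usual stability hypothesis for fronts \cite{Hen,Kap}. For $I=1$ it holds whenever $f$ is bistable and balanced with stable zeros in $(0,1)$. For some results we also assume symmetry.
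\begin{itemize}
\item[(S)] There is an involution $\theta$ of $S$, extended affinely to the simplex, such that the dynamics is invariant under $\eta\mapsto(\theta\eta_{-x})_x$ and $\theta U(z)=U(-z)$.
\end{itemize}

\begin{exa}
Let $I=1$, write $s_x=2\eta_x-1$, and let the spin at $0$ flip at rate
\[
1-\gamma s_0(s_{e_1}+s_{-e_1})+\gamma^2s_{e_1}s_{-e_1}+\gamma'(1-s_{e_2}s_{-e_2}),
\]
with $\frac12<\gamma<1$ and $0\le\gamma'<2\gamma-1$. The magnetization $m$ has reaction term $2(2\gamma-1-\gamma')m-2(\gamma^2-\gamma')m^3$, so {\rm(W)} and {\rm(S)} hold. The case $\gamma'=0$ is the model of \cite{DFL}. For $\gamma'>0$ the dynamics is not attractive.
\end{exa}

It is convenient to take the width of the layer as the unit of length. Put
\[
\La=\sqrt K,\qquad n=N/\sqrt K,\qquad \LL=n^{-1}\Z^d,
\]
and multiply macroscopic lengths by $\La$ and times by $\La^2$. We obtain a process $\eta_s$ with generator $n^2L_K+L_G$ on $\LL/\La\Z^d$. We also consider this process on all of $\LL$.

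Functions on $\LL$ are extended to $\R^d$ as constants on lattice cells. Partition the torus into boxes, called blocks, whose sides contain between $\sqrt n$ and $2\sqrt n$ sites, and extend the partition periodically. We write $\eb(x)$ for the average of $\eta$ over the block containing $x$.

A \emph{plane} is an affine function $a(x)=e\cdot x+a(0)$ with $|e|=1$, and $U_a=U\circ a$. A quantity is \emph{negligible} if it is $O(n^{-D})$ for every $D$. An event holds \emph{with overwhelming probability} if its complement has negligible probability.

\subsection{Main result: the hydrodynamic limit}

The next condition says that a flat interface with normal $e$ has macroscopic speed $\omega(e)$. It concerns expectations only, and only the time during which curvature would displace an interface by one layer width.
\begin{itemize}
\item[(F)] There are $\epsilon_0>0$ and $\omega\in C^\infty(S^{d-1})$ such that, for large $N$ and every plane $a$, the process on $\LL$ started from $\nu_{U_a}$ satisfies
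\[
\big|\E\,\eb_s(x)-U\big(a(x)+\omega(e)s/\La\big)\big|\le N^{-\epsilon_0},\qquad x\in\R^d,\quad 1\le s\le\La .
\]
\end{itemize}
Let $\Gamma_t$, $0\le t\le T$, be a smooth family of closed hypersurfaces in $\T^d=\R^d/\Z^d$ bounding open sets $O_t$. Let $\zeta_{\Gamma_t}$ be the signed distance, positive in $O_t$. We assume that
\begin{equation}\label{flow}
\partial_t\zeta_{\Gamma_t}=\Delta\zeta_{\Gamma_t}+\omega(\nabla\zeta_{\Gamma_t})\quad\text{on }\Gamma_t .
\end{equation}
For $\omega=0$ this is $V=\kappa$. The initial law has to be close to a layer around $\Gamma_0$.
\begin{itemize}
\item[(IC)] For some $\epsilon_0>0$, with probability tending to one,
\[
\sup_{v\in\T^d}\big|\eb_0(\La v)-U(\La\zeta_{\Gamma_0}(v))\big|\le N^{-\epsilon_0}.
\]
\end{itemize}
In the range of $K$ below, the product measure with this profile satisfies (IC).

\begin{thm}[Hydrodynamic limit]\label{main}
Let $d\ge3$, $\epsilon>0$ and $N^\epsilon\le K\le N^{2-\epsilon}$. Assume {\rm(W)}, {\rm(F)} and {\rm(IC)}, and let $\Gamma_t$ solve \eqref{flow}. There is $\epsilon_1>0$ with the following property. For each $t\in(0,T]$, with probability tending to one, there is a hypersurface $\Sigma$ within $N^{-\epsilon_1}$ of $\Gamma_t$ in $C^2$ such that
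\[
\sup_{v\in\T^d}\big|\eb_{Kt}(\La v)-U(\La\zeta_\Sigma(v))\big|\le N^{-\epsilon_1}.
\]
In particular, the empirical measure at macroscopic time $t$ converges weakly in probability to the measure with density $\alpha_2$ on $O_t$ and $\alpha_1$ elsewhere.
\end{thm}

\begin{thm}[Flat interfaces]\label{flat}
Let $d\ge3$ and assume {\rm(W)} and {\rm(S)}. For every $p$ there is $\epsilon_0>0$ such that the process on $\LL$ started from $\nu_{U_a}$ satisfies $|\eb_s(x)-U_a(x)|\le n^{-\epsilon_0}$ with overwhelming probability, uniformly in the plane $a$, in $x$ and in $1\le s\le n^p$.
\end{thm}

In the range of Theorem \ref{main} we have $n^{\epsilon/2}\le\La\le n^{2/\epsilon}$ and $N^{\epsilon/2}\le n\le N$. Thus (S) implies (F) with $\omega=0$.

\begin{cor}
Under {\rm(W)}, {\rm(S)} and {\rm(IC)}, in dimension $d\ge3$, the interface converges to mean curvature flow for as long as this flow is smooth, whenever $N^\epsilon\le K\le N^{2-\epsilon}$ for some $\epsilon>0$.
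\end{cor}

\subsection{Proof outline for the hydrodynamic limit}

We borrow the notation $\prec$ from random matrix theory \cite{EKY}. We write $X\prec Y$, or $X=\Op(Y)$, if for every $b>0$ we have $|X|\le n^bY$ with overwhelming probability, uniformly in the parameters involved. For polynomially bounded $X$ and deterministic $Y\ge n^{-C}$, this is equivalent to the same bound on every $L^l$ norm of $X$.

A statement with a hypothesis of this form holds uniformly over any fixed family that satisfies the hypothesis. When we iterate a statement polynomially many times, we check that the configurations stay in one such family.

For a small $\beta>0$ put
\begin{equation}\label{par}
\de=n^{-\beta},\qquad \e=\de^{1/2},\qquad \si=\de^{19/10},\qquad M=\de^{-1/10}.
\end{equation}
Here $\de$ is the size of the perturbations of $U_a$ that we allow, $\e$ is a relative error, $\si$ bounds the noise, and $M$ is the ratio of consecutive time scales. The linearized semigroup around $U_a$ is
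\[
T_t=T_t^a=\exp\big(t(\Delta+f'(U_a))\big).
\]

\begin{thm}[Local law]\label{local}
Let $d\ge3$ and $N^\epsilon\le K\le N^{2-\epsilon}$, assume {\rm(W)} and {\rm(F)}, and let $\beta$ be small enough. Put $t_*=\de^{8/5}\La$ and $\varrho_*=\sqrt{t_*}\log^4n$. Suppose that $\eta_0$ is deterministic and that every $x$ has a plane $a_x$ with $|\eb_0-U_{a_x}|\prec\de^{8/5}$ on the ball $B(x,\varrho_*)$. Then for $s\in[t_*/2,t_*]$ and $a=a_x$,
\[
\eb_s(x)=U_a(x)+T^a_s(\eb_0-U_a)(x)+\frac s\La\,\omega(e)\,U'(a(x))+\Op(\si).
\]
\end{thm}

In time $t_*$, curvature displaces the interface by about $\de^{8/5}$, which is much larger than $\si$. Theorem \ref{main} follows by iterating Theorem \ref{local} and absorbing the errors into a small forcing of \eqref{flow}.

The difficulty in Theorem \ref{local} is that $t_*$ can be any power of $n$ while the error remains $\si$. We pass from time $t$ to time $Mt$ by induction. A naive iteration would multiply each error by $M$, so each error has to be restored.
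\begin{itemize}
\item The error in the linear response is restored by comparing with a tilted flat interface.
\item The noise is restored by averaging along the interface.
\item The drift of flat interfaces is controlled by (F), or restored by (S).
\end{itemize}
All three steps need the response to be accurate for perturbations much smaller than $\de$, and to be local up to negligible errors. We obtain both from a stability estimate for \emph{signed} combinations of correlation functions. The key new step is Lemma \ref{upgrade}, which restores the constant in this linear estimate from a pathwise bound.

The dual process and the short-time correlation estimates are in the tradition of \cite{DFL,DP,DN}. Induction on scales as a way to control a weak perturbation of diffusion is familiar from \cite{BK}. The stability of planar fronts for the PDE is studied in \cite{Kap,dRvW}.

\subsection{Discussion}

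\paragraph{On condition (F).} Without (S), Theorem \ref{main} reduces the problem to flat interfaces, and we do not compute their speed in general. One case is immediate. If $K$ is a sufficiently small power of $N$, estimate \eqref{base} below gives (F) with $\omega=0$ under (W) alone.

\paragraph{On the other assumptions.} We use $d\ge3$ in an essential way in \eqref{mart}. For $d=2$ a flat interface is expected to wander over many layer widths in polynomial time, and our argument does not apply. We treat constant exchange rates only, because the dual process is not available for the speed change of \cite{FMST}. We also do not treat the generation of the interface, singularities of the flow, or $K=N^{2-o(1)}$.

\paragraph{Organization of the paper.} Section \ref{s2} derives Theorem \ref{main} from Theorem \ref{local}. Section \ref{s3} proves Theorems \ref{local} and \ref{flat} by one induction.

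\section{Proof of Theorem \ref{main}}\label{s2}

\subsection{Bounds on the linearized semigroup}

Given a plane $a$, write $x=(x',z)$ with $z=a(x)$, and let $P_t$ be the heat semigroup in $x'\in\R^{d-1}$. Let $\psi$ be the adjoint null vector of $\partial_z^2+f'(U)$ with $\int\psi\cdot U'=1$. By (W), the functions $\psi$, $U'$ and their derivatives decay exponentially. Norms without a subscript are supremum norms.

\begin{lem}\label{lin}
The following hold uniformly in $a$ and $t>0$.
\begin{enumerate}
\item[\rm(i)] $\|T_t\|\le C$ and $|T_t(x,y)|\le C(t\wedge1)^{-d/2}$. The first derivatives of the kernel have $L^1(dy)$ norm at most $C(t\wedge1)^{-1/2}$. For $t\le1$, $T_t=(1+tf'(U_a))e^{t\Delta}+O(t^{3/2})$.
\item[\rm(ii)] The mass of $|T_t(x,\cdot)|$ outside $B(x,\sqrt t\log^2n)$ is negligible.
\item[\rm(iii)] $T_t(U'(a)g)=U'(a)P_tg$ for scalar functions $g(x')$. For bounded $w$,
\[
T_tw=U'(a)P_th+O(e^{-ct}\|w\|),\qquad h(x')=\int\psi(z)\cdot w(x',z)\,dz .
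\]
\item[\rm(iv)] For a ball $B$ of radius $\varrho$, $\int_B|T_t(x,y)|\,dy\le C(\varrho/\sqrt t)^{d-1}$. If $\varrho\ge\sqrt t$, then $\int_B\sup_x|T_t(x,y)|\,dy\le C(\varrho/\sqrt t)^d$.
\end{enumerate}
\end{lem}

\begin{proof}
The kernel is the product of the kernel of $P_t$ and the kernel $k_t(z,\tilde z)$ of $\exp t(\partial_z^2+f'(U))$. Duhamel's formula bounds $|k_t|$ by $e^{Ct}$ times the heat kernel, and gives (i) for $t\le1$.

By (W), $k_t-U'\otimes\psi$ decays exponentially as an operator on $L^2$. Composing with $k_{1/3}$ on both sides gives
\[
|k_t(z,\tilde z)-U'(z)\otimes\psi(\tilde z)|\le Ce^{-ct},\qquad t\ge1 .
\]
Use this bound for $|z-\tilde z|\le C_1t$ and the Gaussian bound elsewhere, with $C_1$ large. This gives exponential decay in $L^1(d\tilde z)$, and hence (i), (iii) and the first part of (iv).

For (ii), use the Gaussian bound if $t\le\log^2n$ and the exponential decay otherwise. The second part of (iv) follows from $\sup_z|k_t(z,\tilde z)|\le C(|\psi(\tilde z)|+t^{-1/2})$.
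\end{proof}

\subsection{Application of the local law}

Put $\de_1=\de^{8/5}$. Take $\beta$ so small that Theorem \ref{local} holds, $\La\ge\de^{-4}$, and $N^{-\epsilon_0}\le\si$. Fix $t\in(0,T]$ and choose $s\in[t_*/2,t_*]$ such that $Kt/s$ is an integer.

\paragraph{Forced flows.} Fix $\vartheta\in(0,1)$ and add a smooth term $F(t,v)$ to the right-hand side of \eqref{flow}. Suppose that the parabolic H\"older norm $\|F\|_\vartheta$ on $[0,T']\times\T^d$ is small enough, where $T'\le T$. Then the forced flow $\Sigma_t$ started from $\Gamma_0$ exists on $[0,T']$. It is a normal graph over $\Gamma_t$ with $C^{1+\vartheta/2,2+\vartheta}$ norm at most $C\|F\|_\vartheta$, and the constants do not depend on $T'$.

This is standard. The graph function solves a quasilinear parabolic equation, which has the solution $0$ when $F=0$. The Schauder estimate \cite{LSU} for the linearization at $0$ and a continuity argument give the bound.

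In the rescaled variables let $\zeta_r$ be the signed distance to $\La\Sigma_{r/K}$. On the surface it satisfies
\[
\partial_r\zeta=\Delta\zeta+\La^{-1}\omega(\nabla\zeta)+\tilde F,\qquad \tilde F=F/\La .
\]

\paragraph{Choice of the forcing.} We choose $F$ step by step. Put $u=\de^{1/10}s$, and let $\chi\ge0$ be smooth, supported in $(0,1)$, with integral one. Given the surface at time $ks$, set $W_k=\eb_{ks}-U(\zeta_{ks})$ and
\begin{align*}
G_k(x)&=(4\pi u)^{-(d-1)/2}\int_{\R^d}e^{-|x-y|^2/4u}\,\psi(\zeta_{ks}(y))\cdot W_k(y)\,dy,\\
\tilde F(ks+r,x)&=u^{-1}\chi(r/u)\,G_k(x),\qquad 0\le r\le s .
\end{align*}
We claim that, on the event in (IC), with overwhelming probability
\begin{equation}\label{claim}
\|W_k\|\le\de^{-1/100}\si\qquad\text{for all }k\le Kt/s .
\end{equation}
This holds for $k=0$. While it holds and the surfaces have bounded geometry, we have $|G_k|+\sqrt u\,|\nabla G_k|\prec\|W_k\|$. Therefore $|F|\prec\La\|W_k\|/u\prec\de^{0.19}$. Moreover $F$ varies on a parabolic scale $\sqrt u/\La\ge1/\La$.

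Since $\La\le n^{2/\epsilon}$, we can fix $\vartheta$ so small that $\|F\|_\vartheta\le\de^{1/10}$. The forced flow then continues through the next step and stays within $C\de^{1/10}$ of $\Gamma$. In particular its curvatures and its speed are $O(1/\La)$ in the rescaled variables.

\paragraph{One step.} Assume \eqref{claim} up to $k$ and condition on $\eta_{ks}$. Fix $x$. Let $\bar x$ be a nearest point of the surface at time $ks$, and let $a=a_x$ be the signed distance to the tangent plane at $\bar x$.

If $|\zeta_{ks}(x)|>2\varrho_*$, then on $B(x,\varrho_*)$ both $U(\zeta)$ and $U_a$ equal the same $\alpha_i$ up to a negligible error, throughout the step.

Otherwise, in $B(\bar x,4\varrho_*)$ the surface at time $ks+r$ is a graph $\{a+g_r(y')=0\}$. We have $|\nabla^2g|+|\partial_rg|\le C/\La$, and $g_0$ and $\nabla g_0$ vanish at $x'$. Hence $|g|\prec\de_1$ and, by interpolation, $|\nabla g|\prec(\de_1/\La)^{1/2}\le\de_1$. By the exponential decay of $U'$ and $U''$,
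\begin{equation}\label{graph}
U(\zeta_{ks+r})=U_a+U'(a)g_r+\Op(\de_1^2)\quad\text{on }B(x,\varrho_*).
\end{equation}
In both cases Theorem \ref{local} applies. In the first case it gives $W_{k+1}(x)\prec\si$, by Lemma \ref{lin}(iii). In the second case, with $h=\int\psi\cdot W_k\,dz$, it gives
\begin{equation}\label{st1}
\eb_{(k+1)s}(x)=U_a(x)+U'(a(x))\Big\{P_sg_0+P_sh+\frac s\La\omega(e)\Big\}(x')+\Op(\si).
\end{equation}
Here and below, the region outside the ball contributes a negligible amount.

The graph satisfies $\partial_rg=\Delta g+\omega(e)/\La+\tilde F+\Op(\de_1/\La)$, where $\tilde F$ is evaluated on the surface. In the definition of $G_k$ we may replace $\psi(\zeta_{ks})$ by $\psi(a)$. We may also drop the Gaussian factor in the normal direction, because $u\ge\de^{-1}$. Thus $G_k=P_uh+\Op(\de^{1/10}\|W_k\|)$ on the surface. Since $P_{s-r+u}h=P_sh+O(\|h\|u/s)$ for $r\le u$, Duhamel's formula gives
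\[
g_s(x')=\Big\{P_sg_0+P_sh+\frac s\La\omega(e)\Big\}(x')+\Op\big(\de_1^2+\de^{1/10}\|W_k\|\big).
\]
Comparing this with \eqref{graph} and \eqref{st1}, we obtain
\[
W_{k+1}(x)\prec\si+\de^{1/10}\|W_k\| .
\]
A union bound over blocks and steps proves \eqref{claim}. Theorem \ref{main} follows with $\Sigma=\Sigma_t$. \qed

\section{Proof of Theorems \ref{flat} and \ref{local}}\label{s3}

We treat two cases at once. In \emph{case F} we assume (F) and put $t_*=\de^{8/5}\La$. In \emph{case S} we assume (S) and put $\omega=0$ and $t_*=n^p$. In both cases $\varrho_*=\sqrt{t_*}\log^4n$, and $\beta$ is so small that $M\le t_*$.

\subsection{Short times}

We use the graphical construction. Bonds ring at rate $n^2$, and sites receive marks at a constant rate. At a mark at $y$, the type at $y$ is replaced by a function of an independent label and of the types in $y+\cN$. Here $\cN$ is a finite set containing $0$. Let $q=|\cN|$ and
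\[
\tau=\de^{4q},\qquad s_0=\tau^3,\qquad s_1=n^{-1/2}.
\]
A quantity is \emph{tiny} if it is $O(n^{-c})$ with $c>0$ depending only on $d$, once $\beta$ is small. We take $\beta$ so small that the tiny quantities below are less than $s_0^3$.

An \emph{evolution in $\Om$} is a process adapted to a filtration for which the clocks in $\Om$ are Poisson. It follows the graphical rules at every site whose neighbors and $\cN$-neighborhood lie in $\Om$, and is arbitrary elsewhere. The periodic lift of the process on the torus is an evolution in every set of diameter less than $\La/2$.

To find the types on a finite set $A$ at time $s$, follow these sites backward in time along the stirring. When a followed particle meets a mark at $y$, follow all sites of $y+\cN$ as well. This is the \emph{dual process}.

By an exponential moment bound, in time $t\ge1$ the dual travels at most $t\log^2n$ with overwhelming probability. So only a polynomially large region of $\LL$ matters. When we restart the process, we may therefore assume that a bound which holds with overwhelming probability at each point holds at all points, by changing the configuration far away. We do so without further comment.

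Fix a plane $a$ and put $w_s=\eb_s-U_a$. For a finite signed measure $\mu$ on a family of evolutions in $\Om$, define the tensors
\[
v_s(A)=\int\E\Big[\bigotimes_{x\in A}\big(\eta_s(x)-U_a(x)\big)\Big]\,d\mu,\qquad A\subset\LL\text{ finite}.
\]
We call $v$ a \emph{signed solution} in $\Om$, of mass $|\mu|$. A single evolution gives a signed solution of mass one. Put
\[
\|v\|_{m,\Om}=\sup\{\de^{-|A|}|v(A)|:\ A\subset\Om,\ |A|\le m\}.
\]
Let $T_t(x,[y])$ be the integral of the kernel over the cell of $y$. Set $Q_0=\mathrm{Id}$ and
\[
Q_tv(\{x_1,\dots,x_k\})=\sum_{y_1,\dots,y_k\text{ distinct}}\Big(\bigotimes_iT_t(x_i,[y_i])\Big)v(\{y_1,\dots,y_k\}).
\]
By Lemma \ref{lin}, for each fixed $k$ the operator $Q_t$ is bounded and has range $\sqrt t\log^2n$ up to a negligible error. For $t,t'\ge s_0$, coinciding $y_i$ carry a tiny weight, and $Q_tQ_{t'}-Q_{t+t'}$ has tiny norm.

\begin{lem}\label{short}
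For all $k,D$ there is $m$ such that the following hold for $|A|\le k$. Let $\Om$ be the $\sqrt\tau\log^2n$-neighborhood of $A$ in {\rm(a)} and {\rm(c)}, and the $\sqrt s\log^2n$-neighborhood in {\rm(b)}.
\begin{enumerate}
\item[\rm(a)] For $s\le2\tau$, $\ \de^{-|A|}|v_s(A)|\prec\|v_0\|_{m,\Om}+n^{-D}|\mu|$.
\item[\rm(b)] For $s\in[s_0,2\tau]$, $\ \de^{-|A|}|v_s(A)-Q_sv_0(A)|\prec\de^{-1}\sqrt s\,\|v_0\|_{m,\Om}+n^{-D}|\mu|$.
\item[\rm(c)] For one evolution with deterministic $\eta_0$ and $|w_0|\prec\de$ on $\Om$, and for $s\in[s_0,2\tau]$,
\[
v_s(A)=\bigotimes_{x\in A}T_sw_0(x)+\Op(\sqrt s\,\de^{|A|-1}).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $A=\{x_1,\dots,x_k\}$, and let $X_1,\dots,X_k$ be the dual particles started from $A$. They move by stirring alone. Liggett's inequality \cite[Proposition VIII.1.7]{Lig} states that, for any set $B$ and any subfamily of these particles,
\[
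\Pb(X_i(r)\in B\text{ for all }i)\le\prod_i\Pb(X_i(r)\in B).
\]
We draw two consequences for $r\in[s_0/2,2\tau]$.

First, $\Pb(X(r)=y)\le C(n\sqrt r)^{-dk}$, and the particles stay within $\sqrt r\log^2n$ of their starting points with overwhelming probability. Put $\varrho_1=\sqrt{s_1}\log^2n$. Let $l$ be the number of particles that have another one within distance $2\varrho_1$ at time $r$. Counting positions gives
\begin{equation}\label{close}
\Pb(l\ge i)\prec(\varrho_1/\sqrt r)^{di/2},
\end{equation}
and $\varrho_1/\sqrt r$ is tiny.

Second, two particles are neighbors at time $r'$ with probability at most $C(n^2r')^{-d/2}$. Once they are neighbors, they remain so for a time of order $n^{-2}$. Since $d\ge3$, the probability that they are ever neighbors after time $s_1$ is at most $C(n^2s_1)^{-1/2}$. After time $s_1$ we can thus couple the particles with independent walks, and before it they move by at most $\varrho_1$. By the local limit theorem,
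\begin{equation}\label{tv}
\text{the law of $X(r)$ is at tiny total variation distance from }\textstyle\bigotimes_ie^{r\Delta}(x_i,[\,\cdot\,]).
\end{equation}

Let $j$ be the number of marks met by the dual. Given the bond clocks, $j$ is dominated by a birth process, so $\Pb(j\ge i\mid\text{bond clocks})\le C_is^i$. Up to the allowed error we may assume that $j$ is bounded in terms of $k$ and $D$, and that the dual stays in $\Om$.

Call a dual particle \emph{plain} if it never lies in $y+\cN$ at one of these marks. At most $qj$ particles, original or added, are not plain. Given the clocks,
\begin{equation}\label{dual}
\bigotimes_i\big(\eta_s(x_i)-U_a(x_i)\big)=\bigotimes_{i\text{ plain}}\big(\eta_0(X_i)-U_a(x_i)\big)\otimes G,
\end{equation}
where $G$ is bounded and depends on $\eta_0$ at no more than $qj$ other sites.

Expand $G$ in products of the variables $\eta_0-U_a$, and use $U_a(X_i)-U_a(x_i)\prec\sqrt\tau\le\de$. The event of $j$ marks then contributes $\Op(s^j\de^{k-qj})\|v_0\|_{m,\Om}$. Since $s\de^{-q}\le C\sqrt s$, this proves (a), and it shows that the terms with $j\ge1$ are admissible errors in (b).

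For $j=0$ and $s\ge s_0$, the terms containing a factor $U_a(X_i)-U_a(x_i)\prec\sqrt s$ are admissible as well. What remains is $\E\,v_0(X(s))$. By \eqref{tv} and Lemma \ref{lin}(i), this proves (b).

For (c), run the dual only down to time $s_1$, so that $\eta_{s_1}$ replaces $\eta_0$ in \eqref{dual}. With overwhelming probability $\eta_{s_1}(y)$ is determined by the clocks in $B(y,\varrho_1/2)$. As $\sqrt{s_1}$ is much larger than a block,
\[
\E\,\eta_{s_1}(y)=U_a(y)+e^{s_1\Delta}w_0(y)+\text{tiny}.
\]
So each plain particle with no other dual particle within $\varrho_1$ factors out, up to a negligible error, and contributes $\Op(\de)$.

An added particle is within $\varrho_1$ of at most one of the $k-l$ well separated original particles. Hence there are at least $k-l-2qj$ such factors. By \eqref{close}, the terms with $(j,l)\ne(0,0)$ sum to $\Op(\de^k(s\de^{-2q}+\text{tiny}))$, which is admissible. The term $j=l=0$ gives the stated product, by \eqref{tv}.
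\end{proof}

\begin{lem}\label{one}
If $\eta_0$ is deterministic and $|w_0|\prec\de$ on $B(x,1)$, then
\[
w_s(x)=T_sw_0(x)+\Op(\tau\de^2),\qquad s\in[s_0,2\tau].
\]
\end{lem}

\begin{proof}
By duality we may work on $\LL$ and assume that $|w_0|\prec\de$ everywhere. Let $\varphi_r$, $r\le s$, solve the backward discrete heat equation, with $\varphi_s$ the uniform probability on the block of $x$. Then
\begin{equation}\label{dyn}
\langle\varphi_r,\eta_r\rangle=\langle\varphi_0,\eta_0\rangle+\int_0^r\sum_y\varphi_{r'}(y)R(\tau_y\eta_{r'})\,dr'+\mathcal M_r .
\end{equation}
The martingale $\mathcal M$ has jumps and predictable variation $O(n^{-d/2})$, by the energy identity for $\varphi$. So it is tiny with overwhelming probability. Also
\[
\langle\varphi_0,\eta_0\rangle=U_a(x)+s\Delta U_a(x)+e^{s\Delta}w_0(x)+O(s^2)+\text{tiny}.
\]

Expand $R(\tau_y\eta_r)$ in products of the variables $\eta_r-U_a$ on $y+\cN$. The constant term is $f(U_a(y))+O(1/n)$. The coefficients of the linear terms add up to $f'(U_a(y))+O(1/n)$.

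For $r\ge s_0$, the $\varphi_r$-average of a product of degree at least two is $\Op(\de^2)$. To see this, expand its $2l$-th moment as a sum over $2l$ sites. The tuples in which $i$ of the neighborhoods overlap with others have weight $O(n^{-di/4})$. By Lemma \ref{short}(c), their expectation is $\Op(\de^{2(2l-i)})$.

The measure $\varphi_r$ is concentrated within $\sqrt\tau\log^2n$ of $x$, and a shift by one site changes it by a tiny amount in $\ell^1$. By \eqref{dyn}, $\langle\varphi_r,\eta_r-U_a\rangle=e^{s\Delta}w_0(x)+\Op(\sqrt\tau)$. Since $\sqrt\tau\le\de^2$, the integrand in \eqref{dyn} equals
\[
f(U_a(x))+f'(U_a(x))\,e^{s\Delta}w_0(x)+\Op(\de^2)
\]
for $r'\ge s_0$. Earlier times contribute $O(s_0)$. We conclude using $\Delta U_a+f(U_a)=0$ and Lemma \ref{lin}(i).
\end{proof}

\subsection{Key lemmas}

Let $\mathcal I$ be an interval of times and let $\lambda>0$. We say that the stability estimate $\St(\mathcal I,\lambda)$ holds if, for all $k$ and $D$, there are $m$ and $C$ with the following property. For every $b>0$ and all large $n$,
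\begin{equation}\label{S}
\de^{-|A|}|v_t(A)-Q_tv_0(A)|\le n^b\lambda\|v_0\|_{m,\Om}+n^{-D}Z,\qquad Z=|\mu|+\sup_{s\le t}\|v_s\|_{m,\Om}.
\end{equation}
This is required for all $t\in\mathcal I$, all planes, all $|A|\le k$, and all signed solutions in the $C\sqrt t\log^2n$-neighborhood $\Om$ of $A$. It is important that $m$ does not depend on $b$.

The a priori quantity $Z$ enters \eqref{S} only with the factor $n^{-D}$. Thus \eqref{S} controls the difference of two evolutions even when this difference is extremely small. The first lemma extends the estimate in time, at a cost.

\begin{lem}\label{gron}
Let $t\ge\tau$, $\lambda\ge s_0$ and $\lambda t'/t\le\de^{1/10}$. Then $\St([t,2t],\lambda)$ implies $\St([t,t'],\lambda t'/t)$.
\end{lem}

\begin{proof}
Write $s\in[t,t']$ as $Ju$ with $u\in[t,2t]$. For $j\le J$,
\[
v_{ju}-Q_{ju}v_0=\sum_{i<j}\big(Q_{(j-i-1)u}v_{(i+1)u}-Q_{(j-i)u}v_{iu}\big).
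\]
The $i$-th term is $Q_{(j-i-1)u}(v_{(i+1)u}-Q_uv_{iu})$ plus a tiny operator applied to $v_{iu}$.

Put $k_0=k$, and let $k_{i+1}\ge k_i$ be the degree $m$ that the hypothesis provides for $(k_i,D')$, where $D'$ is large. Let $A=\Om_0\subset\Om_1\subset\cdots$ be neighborhoods, each obtained from the previous one by adding a suitable constant multiple of $\sqrt s\log^2n$ to the radius. Put $Y_i=\max_{j\le J}\|v_{ju}\|_{k_i,\Om_i}$.

Fix an integer $L$, and compute $Z$ with $k_L$ and $\Om_L$. For $i<L$,
\begin{equation}\label{g1}
\max_j\|v_{ju}-Q_{ju}v_0\|_{k_i,\Om_i}\le Cn^bJ\lambda\,Y_{i+1}+CJn^{-D'}Z .
\end{equation}
It suffices to consider small $b$, for which $Cn^bJ\lambda\le\de^{1/20}$. Then
\[
Y_i\le C\|v_0\|_{k_L,\Om_L}+\de^{1/20}Y_{i+1}+CJn^{-D'}Z .
\]
Since $Y_L\le Z$, we get $Y_1\le C\|v_0\|_{k_L,\Om_L}+n^{-D-1}Z$ when $L$ and $D'$ are large in terms of $D$ and $\beta$. Insert this in \eqref{g1} with $i=0$.
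\end{proof}

The second lemma removes that cost. Call a deterministic configuration on $\LL$ \emph{$a$-flat} if $|\eb-U_a|\prec\de$ everywhere.

\begin{lem}\label{upgrade}
Let $s_0\le t$, $2t\le t'\le t_*$ and $\tau\de\le\lambda\le1$. Assume $\St([t,2t],\lambda)$ and $\St([t,t'],\de^{1/10})$. Assume also that, for all planes $a$ and all $a$-flat initial configurations,
\begin{equation}\label{path}
w_s=T_sw_0+\Op(\lambda\de),\qquad s_0\le s\le t' .
\end{equation}
Then $\St([t,t'],\lambda)$ holds.
\end{lem}

\begin{proof}
We show that $\St([t,t'],\lambda')$ with $\lambda'\le1$ implies $\St([t,t'],\lambda+\lambda'^2)$. Finitely many applications then give the lemma.

\emph{Product initial data.} Start the process from $\nu_{U_a+w}$, where $|w|\le\de$. Apply \eqref{path} at time $s-s_0$, followed by Lemma \ref{short}(c). For $s\le2s_0$ use Lemma \ref{short}(a),(b) instead. Since $\sqrt{s_0}/\de\le\tau\de$, we obtain
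\begin{equation}\label{prod}
v_s(B)\prec\de^{|B|}\quad(s\le t'),\qquad v_s(B)-Q_sv_0(B)\prec\lambda\de^{|B|}\quad(t\le s\le t').
\end{equation}

\emph{A chain of times.} Given $k$ and $D$, let $m$ be the degree that $\St([t,t'],\lambda')$ provides for $(k,D+3)$. Given $b\in(0,1)$, put $\gamma=b/(10dm)$.

Let $s\in[2t,t']$. Choose $t=t_0<\dots<t_L=s$ with $2\le t_{i+1}/t_i\le n^\gamma$ and with $L$ bounded independently of $n$. Put $u_i=t_{i+1}-t_i$, which lies in $[t,t']$, and
\[
\mathcal R_i[v]=v_{t_{i+1}}-Q_{u_i}v_{t_i}.
\]
Telescoping as in Lemma \ref{gron},
\[
v_s-Q_sv_0=Q_{s-t}(v_t-Q_tv_0)+\sum_iQ_{s-t_{i+1}}\mathcal R_i[v],
\]
up to tiny operators applied to the $v_{t_i}$. The first term is controlled by $\St([t,2t],\lambda)$, and the tiny terms by $\St([t,t'],\lambda')$. It remains to bound $\mathcal R_i[v](B)$ for $|B|\le k$.

\emph{Decomposition into product states.} Let $\Om'$ be the window that \eqref{S} requires for $B$ and time $u_i$. Let $\Om''$ be its $\sqrt{t_i}\log^2n$-neighborhood. We claim that there is a signed combination $\tilde v$ of processes started at time $t_i$ from product measures as in \eqref{prod}, such that:
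\begin{itemize}
\item its mass is at most $Cn^{\gamma dm}\|v_0\|_{m,\Om''}$;
\item $\tilde v_{t_i}=Q_{t_i}v_0$ on subsets of $\Om'$ of size at most $m$, up to a negligible multiple of $|\mu|$.
\end{itemize}
Put $\kappa_y=\sup_x|T_{t_i}(x,[y])|$. By Lemma \ref{lin}(iv), $\sum_{y\in\Om''}\kappa_y\le n^{\gamma d}$ for large $n$. Restrict the sum defining $Q_{t_i}v_0$ to $\Om''$, and expand $v_0$ in coordinates.

On sets of size $l\le m$, the result is a linear combination of symmetrized tensor products of $l$ functions $\phi_1,\dots,\phi_l$. Each of these is a column of some $T_{t_i}(\cdot,[y])/\kappa_y$, so $|\phi_j|\le1$. The absolute values of the coefficients sum to at most $C(\de n^{\gamma d})^l\|v_0\|_{m,\Om''}$.

Let $\xi_1,\dots,\xi_l$ be independent fair signs. Let $\pi_l$ be a finite signed measure on $[-1,1]$ with $\int r^j\,\pi_l(dr)=\mathbf 1_{\{j=l\}}$ for $0\le j\le m$. Put $w=r\de\,l^{-1}\sum_j\xi_j\phi_j$, so that $|w|\le\de$. For $|B'|\le m$, the expression
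\[
\frac{(l/\de)^l}{l!}\int\E\Big[\xi_1\cdots\xi_l\bigotimes_{x\in B'}w(x)\Big]\pi_l(dr)
\]
vanishes if $|B'|\ne l$, and equals the symmetrized product of $\phi_1,\dots,\phi_l$ if $|B'|=l$. The tensor $\bigotimes_{B'}w$ is the correlation function of $\nu_{U_a+w}$. For $l=0$ we use $\nu_{U_a}$. This proves the claim.

\emph{Conclusion.} Write $\mathcal R_i[v]=\mathcal R_i[\tilde v]+\mathcal R_i[v-\tilde v]$. By \eqref{prod},
\[
\de^{-|B|}|\mathcal R_i[\tilde v](B)|\prec\lambda n^{b/10}\|v_0\|_{m,\Om''}.
\]
To the signed solution $v-\tilde v$ apply $\St([t,t'],\lambda')$. By \eqref{prod}, its a priori quantity is at most $nZ$. Its initial value is $v_{t_i}-Q_{t_i}v_0$ up to a negligible error, and we bound this by a second application of $\St([t,t'],\lambda')$. Thus
\[
\de^{-|B|}|\mathcal R_i[v-\tilde v](B)|\le n^{b/2}\lambda'^2\|v_0\|_{m',\Om}+n^{-D-1}Z .
\]
Here $\Om$ is a $C\sqrt s\log^2n$-neighborhood of $A$, and $m'$ and $C$ depend on $k$ and $D$ but not on $b$. Summing over the boundedly many $i$ completes the proof.
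\end{proof}

\subsection{The induction hypothesis}

Call a deterministic configuration, on $\LL$ or on the torus, \emph{almost flat} if every $x$ has a plane $a_x$ with $|\eb-U_{a_x}|\prec\de$ on $B(x,\varrho_*)$. For $M\le t\le t_*$, the hypothesis $H(t)$ consists of four statements.
\begin{itemize}
\item[(H1)] For almost flat initial data and $a=a_x$, $\ w_s(x)=T_sw_0(x)+\Op(\e\de)$ for $s\in[s_0,t]$.
\item[(H2)] $\St([\tau,t],\e)$ holds.
\item[(H3)] For $a$-flat initial data, $\eb_s-\E\,\eb_s\prec\si$ for $s\in[1,t]$.
\item[(H4)] Starting from $\nu_{U_a}$, $\ \E\,w_s=(s/\La)\,\omega(e)U'(a)+\Op(\si)$ for $s\in[1,t]$.
\end{itemize}
In case F, statement (H4) holds for $t=t_*$ by assumption, once $\beta$ is small.

We say that an evolution is \emph{regular} in a ball up to time $s$ if $\eta_0$ is deterministic and $|w_r|\prec\de$ in the ball for $r=0$ and for $r\in[s_0,s]$. In that case $v_r(A)\prec\de^{|A|}$ for $r\in[s_0,s]$ and for $A$ at distance at least $1$ from the complement of the ball. This follows from Lemma \ref{short}(c), applied at time $0$ or at time $r-s_0$. So when we apply \eqref{S} from time $s_0$ on, we have $Z\prec1$.

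\begin{lem}\label{resp}
Let $s\in[1,t]$ and $B=B(x,\sqrt t\log^3n)$. Let $\eta$ and $\tilde\eta$ be evolutions that are regular in $B$ up to time $s$. Write $\|\cdot\|_B$ for the supremum over $B$.
\begin{enumerate}
\item[\rm(a)] Under {\rm(H2)},
\[
\E\,\eb_s(x)-\E\,\tilde\eta^\flat_s(x)=T_s(w_0-\tilde w_0)(x)+\Op\big(\e\|w_0-\tilde w_0\|_B+\de^3\big).
\]
\item[\rm(b)] Under $H(t)$, for every affine function $\ell(y')$ with $\|\ell\|_B\prec\de$,
\[
w_s(x)=T_sw_0(x)+\frac s\La\,\omega(e)U'(a(x))+\Op\big(\si+\e\|w_0-U'(a)\ell\|_B\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $v$ be the difference of the two solutions, so that $v(\emptyset)=0$. By Lemma \ref{short}(c), on the ball of half the radius,
\[
\|v_{s_0}\|_{m}\prec\de^{-1}\big(\|w_0-\tilde w_0\|_B+\sqrt{s_0}\big),\qquad
v_{s_0}(\{y\})=T_{s_0}(w_0-\tilde w_0)(y)+\Op(\sqrt{s_0}).
\]
Apply \eqref{S} on $[s_0,s]$ to single sites, average over the block of $x$, and use $\sqrt{s_0}\le\de^3$.

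(b) We first bound the fluctuations. Extend $\eta_0$ from $B$ to an $a$-flat configuration. By (H1), the process started from it is regular. At time $s_0$ its correlation functions on the half ball agree with those of $\eta$ up to negligible errors, by duality. By \eqref{S}, the same is true at time $s$ on the block of $x$. So the two values of $\eb_s(x)$ have the same moments up to negligible errors. Then (H3) gives $\eb_s(x)-\E\,\eb_s(x)\prec\si$.

For the mean, consider the plane $\hat a=(a+\ell)/|e+\nabla\ell|$. Its normal is $e+\Op(\de)$, and
\[
U_{\hat a}=U_a+U'(a)\ell+\Op(\de^2)\quad\text{on }B .
\]
Start $\tilde\eta$ from $\nu_{U_{\hat a}}$. With overwhelming probability $\tilde\eta_0^\flat-U_{\hat a}$ is tiny. By (H1) for $\hat a$, the process is then regular in $B$ with respect to $a$.

Apply (a) and average over $\tilde\eta_0$. Then use (H4) for $\hat a$, and the identity $T_s(U'(a)\ell)=U'(a)\ell$ from Lemma \ref{lin}(iii). Since $|\omega|s/\La\le C\de$, replacing $\hat a$ by $a$ in the drift term costs $\Op(\de^2)$.
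\end{proof}

\subsection{The induction}

\paragraph{The first scale.} We prove $H(M)$. Start from almost flat data with amplitude $\de_0\prec\de$, and iterate Lemma \ref{one} with steps in $[\tau,2\tau]$. Fix $x$ and $a=a_x$.

As long as the configuration stays within $C(\de_0+\de)$ of $\eb_0$, each step produces an error $\Op(\tau\de^2)$ on $B(x,\varrho_*/2)$. Transport these errors by $T$ and add them. By Lemma \ref{lin}(ii), the region outside this ball is negligible. We obtain
\begin{equation}\label{base}
w_s(x)=T_sw_0(x)+\Op(M\de^2),\qquad s_0\le s\le M .
\end{equation}
Since $\|T_s\|\le C$ and $x$ is arbitrary, the configuration does stay within $C(\de_0+\de)$ of $\eb_0$, by induction on the steps. As $M\de^2=\si$, estimate \eqref{base} gives (H1) and (H3). It also gives (H4) in case S.

By Lemma \ref{short}(b), $\St([s_0,2s_0],\tau\de)$ and $\St([s_0,2\tau],\de^{1/10})$ hold. Lemmas \ref{one} and \ref{upgrade} give $\St([s_0,2\tau],\tau\de)$. Lemma \ref{gron} then gives $\St([\tau,M],M\de)$, and hence (H2).

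\medskip
Now assume $H(t)$ and let $t'=\min(Mt,t_*)$. We prove $H(t')$. Write $s\in[t,t']$ as $Ju$ with $u\in[t/2,t]$ and $J\le2M$. From now on a subscript $k$ refers to time $ku$. Note that $e^{-cu}$ is negligible.

\paragraph{Proof of (H1).} Start from almost flat data, fix $x$, and put $a=a_x$. As long as $\eb_k-\eb_0\prec\de$ everywhere, $\eta_k$ is almost flat. By (H1) at scale $t$, the next step is then regular in $B(x,\varrho_*)$.

Lemma \ref{resp}(b) with $\ell=0$ gives $w_{k+1}=T_uw_k+\Op(\e\de)$ on $B(x,\varrho_*/2)$. The drift term has been absorbed, since it is $O(\de^{8/5})$. Summing as for \eqref{base},
\begin{equation}\label{crude}
w_k=T_{ku}w_0+\Op(M\e\de)\quad\text{on }B(x,\varrho_*/3).
\end{equation}
Since $M\e\ll1$, the configurations remain in one almost flat family, and \eqref{crude} holds for all $k\le J$.

We now remove the factor $M$. For $k\ge1$, Lemma \ref{lin}(iii) gives $T_{ku}w_0=U'(a)h_k$ up to a negligible error. In the ball of \eqref{crude} we have $|\nabla^ih_k|\prec\de(ku)^{-i/2}$ for $i\le2$.

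At a point $y\in B(x,\varrho_*/4)$, take for $\ell$ the first-order Taylor polynomial of $h_k$ at $y'$. By \eqref{crude},
\[
\|w_k-U'(a)\ell\|_{B(y,\sqrt t\log^3n)}\prec\de/k+M\e\de .
\]
By Lemma \ref{resp}(b), the error in step $k$, apart from the drift, is $\Op(\si+\e\de/k+M\e^2\de)$. The error in step $0$ is $\Op(\e\de)$, and the drift terms add up to $O(\de^{8/5})$. The total error is therefore
\[
\Op\big(M\si+\e\de\log M+M^2\e^2\de+\de^{8/5}\big)=\Op(\e\de),
\]
by \eqref{par}.

\paragraph{Proof of (H2).} Lemma \ref{gron} gives $\St([t/2,t'],2M\e)$, and $2M\e\le\de^{1/10}$. We have just proved \eqref{path} with $\lambda=\e$. Lemma \ref{upgrade} gives $\St([t/2,t'],\e)$.

\paragraph{Proof of (H3).} Start from $a$-flat data and put
\[
\xi_k=\eb_{k+1}-\E[\eb_{k+1}\mid\eta_k].
\]
These are martingale differences, and $\xi_k\prec\si$ by (H3) at scale $t$.

We first show that, given an $a$-flat $\eta_k$, the conditional expectation of $\xi_k(y_1)\otimes\dots\otimes\xi_k(y_{2l})$ is negligible if $y_1$ is at distance more than $\varrho=3\sqrt t\log^3n$ from the other points.

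Run two independent copies of the process from $\eta_k$. Use the first on $B(y_1,\varrho/3)$ and the second elsewhere. The result is an evolution in the union of the balls $B(y_i,\varrho/3)$, and it is regular in each of them. After time $s_0$, its correlation functions well inside these balls agree with the true ones up to negligible errors, by duality. By (H2), the same holds after time $u$ on the blocks of the $y_i$. For the glued process the expectation factorizes and vanishes.

Now expand the $2l$-th conditional moment of $T_{ju}\xi_k(x)$, where $j\ge1$. Only tuples without an isolated point contribute. In such a tuple, the graph that joins points at distance at most $\varrho$ has a spanning forest with at least $l$ edges. By Lemma \ref{lin}(iv), each edge costs a factor $\Op(j^{-(d-1)/2})$. Hence
\[
T_{ju}\xi_k(x)\prec\si j^{-(d-1)/4}.
\]
Burkholder's inequality and $d\ge3$ give, for all $k\le J$,
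\begin{equation}\label{mart}
\sum_{i<k}T_{(k-1-i)u}\,\xi_i(x)\prec\si\Big(1+\sum_{j=1}^Jj^{-(d-1)/2}\Big)^{1/2}\prec\si .
\end{equation}

Let $\tilde\eta$ be an independent copy of the process with the same initial configuration, and put $V_k=\eb_k-\tilde\eta^\flat_k$. Suppose that $V_k\prec\lambda$ uniformly in $k$ and in space. This is true for $\lambda=\de$. By Lemma \ref{resp}(a),
\[
V_{k+1}=T_uV_k+\xi_k-\tilde\xi_k+\Op(\e\lambda+\de^3).
\]
With \eqref{mart}, this yields $V_k\prec\si+M\e\lambda$. As $M\e=\de^{2/5}$, finitely many repetitions give $V_k\prec\si$. Jensen's inequality, applied to moments, gives (H3).

\paragraph{Proof of (H4) in case S.} Start from $\nu_{U_a}$, so that $w_0$ is tiny. If $w_k\prec\lambda$ uniformly, then Lemma \ref{resp}(b) with $\ell=0$ gives $w_k\prec M\si+M\e\lambda$. Starting from $\lambda=\de$ and repeating, we get $w_k\prec M\si$.

Apply the lemma once more in the last step. Since $M\e\le1$, we get $w_J=T_uw_{J-1}+\Op(\si)$. By Lemma \ref{lin}(iii),
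\begin{equation}\label{mean}
\E\,w_s(x)=U'(a(x))\,h(x')+\Op(\si)
\end{equation}
for a deterministic scalar function $h$. It remains to show that $h\prec\si$.

Let $a(y)=0$ and let $y_0$ be the center of the block of $y$. The reflection through $y_0$ preserves $\LL$ and this block. Combined with $\theta$, it preserves the dynamics. It maps $\nu_{U_a}$ to the product measure with profile $U(a-2a(y_0))$, and this profile differs from $U_a$ by a tiny amount.

We have already proved (H1) and (H2) at scale $t'$, so Lemma \ref{resp}(a) applies to these two processes. It gives
\[
\theta\big(\E\,\eb_s(y)\big)=\E\,\eb_s(y)+\Op(\de^3).
\]
By (S), $\theta$ fixes $U(0)$ and its linear part maps $U'(0)$ to $-U'(0)$. Hence \eqref{mean} implies $U'(0)h(y')\prec\si$. Finally $U'(0)\ne0$, since otherwise $U$ would be even and $\alpha_1=\alpha_2$. This proves (H4).

\paragraph{Conclusion.} Since $t_*$ is at most a power of $n$, a number of induction steps independent of $n$ gives $H(t_*)$.

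In case S, statements (H3) and (H4) give Theorem \ref{flat}, with any $\epsilon_0<19\beta/10$.

In case F, the initial configuration of Theorem \ref{local} is almost flat. By (H1), the process is regular in $B(x,\varrho_*)$ with respect to $a_x$. Lemma \ref{resp}(b) with $\ell=0$ gives the asserted formula, with an error $\Op(\si+\e\de^{8/5})=\Op(\si)$. \qed

\end{document}
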